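\documentclass[letterpaper]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Dg}{D^{\mathrm b}_{\gr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\cRHom}{R\mathcal{H}\mathit{om}}
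\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Resolutions of the diagonal on flag varieties]{Staggered sheaves and resolutions of the diagonal on flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex semisimple group, and let $P$ be a parabolic subgroup. We construct a resolution of the diagonal of $G/P$, of length exactly $\dim G/P$, by direct sums of external tensor products of homogeneous vector bundles. This extends to all Dynkin types the resolutions that Beilinson and Kapranov found in type $A$ and for quadrics. The main step is to show that the simple modules over the noncommutative Grothendieck resolution push forward to staggered sheaves on $G/P$.
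\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a smooth complex projective variety of dimension $d$, and let $\Delta \subset X \times X$ be the diagonal. When $X$ is a projective space, Beilinson~\cite{bei} found an exact sequence
\begin{equation}\label{eqn:res}
0 \to \cC_d \to \cdots \to \cC_1 \to \cC_0 \to \cO_\Delta \to 0
\end{equation}
with two special features:
\begin{itemize}
\item Each $\cC_j$ is a finite direct sum of sheaves $\cV \boxtimes \cV'$, where $\cV$ and $\cV'$ are vector bundles on $X$.
\item Its length is $d$, the least possible for a locally free resolution of $\cO_\Delta$.
\end{itemize}
We call such a sequence a \emph{Beilinson resolution}. It allows one to rebuild any coherent sheaf from the cohomology of finitely many twists, by a spectral sequence with only $d+1$ columns. Kapranov~\cite{kap} constructed Beilinson resolutions for quadrics and for flag varieties of type $A$, and Hanlon, Hicks, and Lazarev~\cite{hhl} did so for toric varieties. Their existence is a strong restriction on $X$. On a curve of positive genus, for example, $\cO_\Delta$ is not even a direct summand of the cone of a map between sums of external products~\cite{ola}.

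For a flag variety $X = G/P$ of arbitrary type, no Beilinson resolution has been available. Rouquier~\cite[\S 7]{rou} points to this case after recalling Kapranov's work, and B\"ohning~\cite{boh} names the lack of such resolutions as a difficulty in studying the derived category of $G/P$. The obvious method is to write $\Delta$ as the zero scheme of a section of a bundle of rank $d$ and take the Koszul complex, but this is impossible for $G/B$ in most types~\cite{kp}. Bode~\cite{bod} studied symplectic Grassmannians of planes, starting from an infinite resolution. On any $X$, truncating an infinite resolution exhibits $\cO_\Delta$ as a direct summand of a complex of external products of length $2d$~\cite[\S 7]{rou}. The full exceptional collections of Samokhin and van der Kallen~\cite{svdk} filter $\cO_\Delta$ by external products of complexes, but with one layer for each Schubert cell.

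Our approach rests on an idea from Achar's paper~\cite{ach}. There, an equivariant vector bundle carries an integer called its \emph{step}, and the step is added to the cohomological degree to form the \emph{staggered degree}. Grothendieck--Serre duality reverses staggered degrees, with an offset given by the staggered codimension. Achar uses this to construct self-dual $t$-structures. We use it to convert a filtration by steps into a resolution.

The steps come from the action of $\Gm$ on the Grothendieck resolution $\tilde\fg$. Bezrukavnikov and Mirkovi\'c~\cite{bm} constructed a tilting bundle $\cE$ on $\tilde\fg$ with a positively graded endomorphism algebra. The steps of $\cE$ along the zero section give a filtration of $\cO_\Delta$ by external products. One factor of each product is a vector bundle, and the other is the direct image on $X$ of a simple module $\cS_i$. Suppose the steps that contribute fill an interval $[a,b]$. A duality argument confines the staggered degrees of the direct image of $\cS_i$ to $[a, b-d]$. In particular, $b - a \ge d$. If equality holds, then this direct image is a staggered sheaf, and the filtration is a Beilinson resolution. To prove equality, we apply the same lower bound to a second tilting bundle, obtained from $\cE$ by the braid group action, and we show that the lengths of the two intervals add up to at most $2d$.

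The result is Theorem~\ref{thm:main}: \emph{every flag variety $G/P$ has a Beilinson resolution by homogeneous vector bundles.} It follows that the diagonal dimension of $G/P$ is $d$. The proof is uniform in $G$ and $P$. It depends on the positivity theorem of~\cite{bm}, and for that reason it extends to large positive characteristic but not to all characteristics. We also do not give closed formulas for the bundles that occur.

Several of the intermediate steps have antecedents. Complexes lying in a single staggered degree are the linear complexes of Koszul duality~\cite{bgs}, and the two-sided estimate in Proposition~\ref{prop:stag} adapts Kaledin's argument for Koszulity in~\cite[\S 5.5]{bm}. Proposition~\ref{prop:pair} is a form of the duality between opposite stable bases~\cite{lus,szz}. The equality $b - a = d$ has a counterpart in large characteristic, where parabolic baby Verma modules have Loewy length $d+1$ by work of Andersen and Kaneda~\cite{ank} and Abe and Kaneda~\cite{abk}; see also Riche~\cite{ri2}. Kaneda and Ye~\cite{ky} proposed using the socle layers of these modules to construct exceptional bundles on $G/P$. We do not use these modular results.

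\medskip

Section~\ref{sect:prelim} fixes notation. Sections~\ref{sect:stag} and~\ref{sect:diag} concern tilting bundles on the total space of a vector bundle: the first bounds staggered degrees, and the second gives a criterion for the existence of a Beilinson resolution. In Section~\ref{sect:groth}, we recall what we need about $\tilde\fg$, and in Section~\ref{sect:width}, we prove that $b - a = d$. The main theorem and its consequences are in Section~\ref{sect:main}. Section~\ref{sect:examples} works out two examples.

\section{Preliminaries}
\label{sect:prelim}

\subsection{Notation and assumptions}

Varieties are over $\C$, except in Corollaries~\ref{cor:fields} and~\ref{cor:ddim}. Direct images, inverse images, and duals are derived. A \emph{graded} sheaf is a $\Gm$-equivariant one, and $\Dg(Y)$ is the bounded derived category of graded coherent sheaves on $Y$. The shift of grading $\la n\ra$ is normalized so that $\cO\la n\ra$ is generated in degree $n$. The symbols $\Hom$, $\Ext$, and $\RHom$ refer to nonequivariant morphisms, with their natural grading. Thus, $\Hom(\cF,\cG)_n$ is the space of graded morphisms $\cF\la n\ra \to \cG$.

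\subsection{Steps and staggered degrees}

Let $X$ be a smooth variety on which $\Gm$ acts trivially. A graded complex on $X$ has a canonical decomposition
\[
\cF = \bigoplus_{t \in \Z} \cF^{(t)}\la t\ra
\]
in which the $\cF^{(t)}$ are ungraded complexes. The integers $t$ with $\cF^{(t)} \ne 0$ are the \emph{steps} of $\cF$. Following~\cite{ach}, we assign \emph{staggered degree} $k+t$ to $H^k(\cF^{(t)})$. The same terms apply to complexes of graded vector spaces.

\begin{defn}
The complex $\cF$ is a \emph{staggered bundle of degree $a$} if for each $t$ we have $\cF^{(t)} \simeq \cV_t[t-a]$ for some vector bundle $\cV_t$.
\end{defn}

When $X$ is a homogeneous space for a group $G$, the $(G \times \Gm)$-equivariant staggered bundles of degree $a$ (with finitely many steps) form the heart of the staggered $t$-structure of perversity $a$; see~\cite[\S 9]{ach}.

\begin{lem}\label{lem:fiber}
Suppose each $\cF^{(t)}$ is a bounded coherent complex. If the derived fiber of $\cF$ at every closed point lies in staggered degree $a$, then $\cF$ is a staggered bundle of degree $a$.
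\end{lem}
\begin{proof}
The fibers of $\cF^{(t)}$ lie in cohomological degree $a-t$. Hence a minimal free resolution of $\cF^{(t)}$ over any local ring of $X$ has only one nonzero term, in that degree.
\end{proof}

\begin{lem}\label{lem:postnikov}
Let $0 = \cF_{-1} \to \cF_0 \to \cdots \to \cF_d$ be morphisms in the derived category of an abelian category. Suppose that the cone of $\cF_{j-1} \to \cF_j$ is $\cC_j[j]$, and that $\cC_0, \ldots, \cC_d$ and $\cF_d$ all lie in the abelian category. Then there is an exact sequence $0 \to \cC_d \to \cdots \to \cC_0 \to \cF_d \to 0$.
\end{lem}
\begin{proof}
The long exact cohomology sequences form an exact couple. The first page of its spectral sequence has a single nonzero row, which is a complex $\cC_d \to \cdots \to \cC_0$. The homology of this complex at $\cC_j$ is therefore $H^{-j}(\cF_d)$.
\end{proof}

\subsection{Positive tilting bundles}
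\label{subsect:tilt}

Let $\pi: Y \to Z$ be a vector bundle over a connected smooth projective variety, and assume that $Y$ is projective over an affine variety. Let $\Gm$ scale the fibers, so that linear functions on them have degree $2$. We identify $Z$ with the zero section. By the \emph{steps} of a graded vector bundle $\cF$ on $Y$, we mean those of $\cF|_Z$, and we write $\cF^{(t)} = (\cF|_Z)^{(t)}$. The \emph{width} of $\cF$ is its largest step minus its smallest. By the graded Nakayama lemma,
\begin{equation}\label{eqn:steps}
\text{if all steps of $\cF$ are at least $c$, then $H^k(Y,\cF)_n = 0$ for all $k$ and all $n < c$.}
\end{equation}

\begin{defn}
A \emph{positive tilting bundle} on $Y$ is a graded vector bundle $\cE = \bigoplus_{i \in \Lambda} \cE_i$, with nonzero summands $\cE_i$, such that:
\begin{enumerate}
\item[(T1)] $\Ext^k(\cE,\cE) = 0$ for $k \ne 0$, and $\cE$ generates the derived category of quasicoherent sheaves on $Y$.
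\item[(T2)] The algebra $A = \End(\cE)$ has $A_n = 0$ for $n < 0$, and $A_0$ is spanned by the projections onto the $\cE_i$.
\end{enumerate}
\end{defn}

Under~(T1), the functor $\RHom(\cE,-)$ is an equivalence from the bounded derived category of coherent sheaves to that of finitely generated right $A$-modules, and likewise in the graded setting (see~\cite[\S 1.4]{bm}). The \emph{$\cE$-$t$-structure} is the one obtained from the standard $t$-structure on modules. Under~(T2), the simple graded modules are one-dimensional. They correspond, up to shift, to objects $\cS_i \in \Dg(Y)$ with
\[
\RHom(\cE_j, \cS_i) =
\begin{cases}
\C \text{, in cohomological degree $0$ and step $0$,} & \text{if $i = j$,} \\
0 & \text{otherwise.}
\end{cases}
\]

A \emph{minimal complex} is a bounded complex $\cP$ whose terms are finite direct sums of bundles $\cE_i\la n\ra$, and whose differentials have entries in $A_{>0}$. Since $Y$ is smooth, every object of $\Dg(Y)$ is perfect, and so is isomorphic to a minimal complex. The complex $\Hom(\cP,\cS_i)$ computing $\RHom(\cP, \cS_i)$ has zero differential. Each summand $\cE_i\la n\ra$ of $\cP^k$ contributes to it one copy of $\C$, in cohomological degree $-k$ and step $-n$.

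\section{Staggered Degrees of Simple Objects}
\label{sect:stag}

Let $\cE$ be a positive tilting bundle on $Y$. For $J \subset \Lambda$, put $\cE_J = \bigoplus_{i \in J} \cE_i$. We first show that the lowest staggered degree in a minimal complex is visible in its cohomology.

\begin{lem}\label{lem:min}
Let $\cP$ be a nonzero minimal complex, and let $\delta$ be the least value of $k+n$ over all summands $\cE_i\la n\ra$ of all terms $\cP^k$. Then one of the summands with $k+n = \delta$ satisfies $\Ext^k(\cE_i,\cP)_n \ne 0$.
\end{lem}
\begin{proof}
Among the summands with $k + n = \delta$, choose one with $k$ as large as possible. A nonzero entry of the differential from this summand to $\cE_{i'}\la n'\ra \subset \cP^{k+1}$ would have degree $n - n' \ge 1$. We would then have $(k+1) + n' \le \delta$, contrary to our choice. So the inclusion of the summand is a chain map $\cE_i\la n\ra[-k] \to \cP$. If it were null-homotopic, the identity of $\cE_i$ would lie in the ideal $A_{>0}$. It is thus nonzero in the homotopy category, and by~(T1) it remains nonzero in the derived category.
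\end{proof}

The dual $\cE^\vee$ is also a positive tilting bundle, and the dual of a minimal complex is a minimal complex for $\cE^\vee$. Applying Lemma~\ref{lem:min} to both gives the basic estimate of this paper.

\begin{prop}\label{prop:stag}
Let $p: Z \to X$ be a smooth surjective morphism to a smooth variety of dimension $d$, and let $f = p \circ \pi$. Let $J \subset \Lambda$ be a subset such that $f_*\cS_i = 0$ for $i \notin J$. Then $J$ is nonempty. If $a$ and $b$ are the smallest and largest steps of $\cE_J$, then the following hold.
\begin{enumerate}
\item The staggered degrees of the derived fibers of each $f_*\cS_i$ lie in $[a, b-d]$.
\item We have $b - a \ge d$.
\item If $b - a = d$, then each $f_*\cS_i$ is a staggered bundle of degree $a$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a closed point $x \in X$, and let $Y_x = f^{-1}(x)$, a vector bundle over $p^{-1}(x)$. Let $\cP$ be a minimal complex representing $f^*\cO_x = \cO_{Y_x}$. Since $\Gm$ acts trivially on $X$, we have $\cO_x^\vee \simeq \cO_x[-d]$, with no shift of grading. Hence $\cP^\vee \simeq \cO_{Y_x}[-d]$, and the derived fiber of $f_*\cS_i$ at $x$ is
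\[
R\Gamma(Y, \cS_i \otimes^L f^*\cO_x) \simeq \RHom(\cP^\vee, \cS_i) \simeq \RHom(\cP,\cS_i)[d].
\]
Each summand $\cE_i\la n\ra \subset \cP^k$ therefore contributes to this fiber one copy of $\C$, in staggered degree $-(k+n) - d$, and there are no other contributions. In particular, only indices $i \in J$ occur in $\cP$. Since $\cP \ne 0$, the set $J$ is nonempty.

For $i \in J$, the steps of $\cE_i^\vee$ are at least $-b$. By~\eqref{eqn:steps}, applied to $Y_x$, the space
\[
\Ext^k(\cE_i,\cP)_n = H^k(Y_x, \cE_i^\vee|_{Y_x})_n
\]
vanishes unless $k \ge 0$ and $n \ge -b$. Lemma~\ref{lem:min} now shows that every summand $\cE_i\la n\ra \subset \cP^k$ has $k + n \ge -b$. In the same way,
\[
\Ext^k(\cE_i^\vee,\cP^\vee)_n = H^{k-d}(Y_x, \cE_i|_{Y_x})_n
\]
vanishes unless $k \ge d$ and $n \ge a$. A summand $\cE_i\la n\ra$ of $\cP^k$ gives a summand $\cE_i^\vee\la -n\ra$ of $\cP^\vee$ in degree $-k$, so Lemma~\ref{lem:min}, applied to $\cP^\vee$, shows that $-(k+n) \ge d + a$. Together, these inequalities say that
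\[
a \le -(k+n) - d \le b - d.
\]
This proves~(1). It also proves~(2), because $\cP$ has at least one summand. Each $(f_*\cS_i)^{(t)}$ is a bounded coherent complex, since the graded pieces of $\pi_*\cO_Y$ are coherent and $p$ is proper. So~(3) follows from~(1) and Lemma~\ref{lem:fiber}.
\end{proof}

\section{Resolving the Diagonal}
\label{sect:diag}

We retain the notation of Proposition~\ref{prop:stag}.

\begin{thm}\label{thm:crit}
Assume that $p_*\cO_Z \simeq \cO_X$, that $b - a = d$, and that for all $i \in J$ and all $t$, there is a vector bundle $\cM_{i,t}$ on $X$ with $\cE_i^{(t)} \simeq p^*\cM_{i,t}$. Define vector bundles $\cV_{i,t}$ by $(f_*\cS_i)^{(t)} \simeq \cV_{i,t}[t-a]$. Then $X$ has a Beilinson resolution~\eqref{eqn:res} with
\[
\cC_j = \bigoplus_{i \in J} \cV_{i,a+j} \boxtimes \cM_{i,a+j}^\vee.
\]
Suppose also that a linear algebraic group $G$ acts compatibly on $Y$, $Z$, and $X$, commuting with $\Gm$, and that each $\cE_i$ is $(G \times \Gm)$-equivariant. Then the $\cV_{i,t}$, the $\cM_{i,t}$, and the resolution are $G$-equivariant.
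\end{thm}
\begin{proof}
For an affine open set $U \subset Z$, the pull-back of $\cE$ to $Y \times U$ satisfies~(T1), with endomorphism algebra $A \otimes \cO(U)$. Therefore, the functor
\[
\Psi(\cF) = \mathrm{pr}_{2*}\cRHom(\mathrm{pr}_1^*\cE, \cF),
\]
from complexes on $Y \times Z$ to complexes of $(A \otimes \cO_Z)$-modules, has left adjoint $\Phi(\cN) = \cN \otimes^L_A \cE$, and the counit $\Phi\Psi(\cF) \to \cF$ is an isomorphism.

Let $\Gamma \subset Y \times Z$ be the graph of the zero section. Then $\Psi(\cO_\Gamma)$ is the sheaf of graded modules $\cN = \cE^\vee|_Z$. Its component of degree $-t$ is $\bigoplus_{i \in \Lambda} (\cE_i^{(t)})^\vee$. By~(T2), the sum $\cN_{\ge -t}$ of the components of degree at least $-t$ is a submodule, and $A_{>0}$ annihilates $\cN_{\ge -t}/\cN_{\ge -t+1}$. The objects $\Phi(\cN_{\ge -t})$ thus form a finite filtration of $\cO_\Gamma$, increasing with $t$, whose $t$-th layer is
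\[
\bigoplus_{i \in \Lambda} \cS_i\la -t\ra \boxtimes (\cE_i^{(t)})^\vee.
\]

Now apply $(f \times p)_*$. Since $p_*\cO_Z \simeq \cO_X$, the image of $\cO_\Gamma$ is $\cO_\Delta$, placed in step $0$. The terms with $i \notin J$ vanish, and the $t$-th layer becomes
\[
\bigoplus_{i \in J} f_*\cS_i\la -t\ra \boxtimes \cM_{i,t}^\vee.
\]
This is zero unless $a \le t \le a + d$. Finally, apply the exact functor $\cF \mapsto \cF^{(0)}$. It leaves $\cO_\Delta$ unchanged, and by Proposition~\ref{prop:stag}(3), it takes the layer with $t = a + j$ to
\[
\bigoplus_{i \in J} (f_*\cS_i)^{(a+j)} \boxtimes \cM_{i,a+j}^\vee \simeq \cC_j[j].
\]
Lemma~\ref{lem:postnikov} now gives the resolution.

In the equivariant setting, $G$ acts on $A$ by graded automorphisms and fixes $A_0$ pointwise. The simple modules and the submodules $\cN_{\ge -t}$ are equivariant. The functor $\Phi$ can be computed by the bar resolution, so it lifts to the equivariant derived categories, together with the counit $\Phi(\cN) \to \cO_\Gamma$. The whole argument may then be carried out with equivariant sheaves, taking $\cM_{i,t} = p_*\cE_i^{(t)}$.
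\end{proof}

\section{Tilting Bundles on the Grothendieck Resolution}
\label{sect:groth}

Let $G$ be a simply connected semisimple group, with Borel subgroup $B$, Weyl group $W$, simple reflections $S$, and longest element $w_0$. Let $\cB = G/B$ and $N = \dim \cB$. From now on, we take
\[
Z = \cB, \qquad Y = \tilde\fg = G \times^B \fb.
\]
The variety $Y$ is projective over $\fg$, and its canonical bundle is trivial.

For $s \in S$, let $P_s$ be the minimal parabolic subgroup, and let $Y_s = G \times^{P_s} \fp_s$. We have proper surjective maps $p_s: \cB \to G/P_s$ and $\pi_s: Y \to Y_s$. Let $\Omega_s$ be the relative cotangent bundle of $p_s$. The map $\pi_s$ factors as
\begin{equation}\label{eqn:divisor}
Y \hookrightarrow Y_s \times_{G/P_s} \cB \to Y_s,
\end{equation}
where the first map is the inclusion of a divisor whose ideal sheaf is the pull-back of $\Omega_s\la 2\ra$. It follows that $\pi_s^! \simeq \pi_s^*\la -2\ra$. Put
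\[
R_s = \pi_s^*\pi_{s*}.
\]
Because $\pi_s$ is surjective, $R_s\cF = 0$ if and only if $\pi_{s*}\cF = 0$.

\subsection{The braid group action}

The variety $Y \times_{Y_s} Y$ has two irreducible components. One is the diagonal. Let $T_s$ be the functor whose kernel is the structure sheaf of the other. The following result is due to Riche~\cite{ri1} and to Bezrukavnikov and Riche~\cite[\S 1]{br}.

\begin{thm}\label{thm:braid}
The functors $T_s$ are autoequivalences of the derived category of coherent sheaves on $Y$, and of its graded and equivariant versions. They satisfy the braid relations of $W$, and there are distinguished triangles
\begin{equation}\label{eqn:tri}
\cF\la 2\ra \to R_s\cF \to T_s\cF \to, \qquad
T_s^{-1}\cF\la 2\ra \to R_s\cF \to \cF \to.
\end{equation}
On the ungraded category, the $T_s$ and the functors $\theta_\lambda = \cO(\lambda) \otimes {-}$ generate an action of the extended affine braid group.
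\end{thm}

We have left out the normalizing grading shift that~\cite{br} includes in $T_s$; this does not affect the braid relations of $W$. The shifts in~\eqref{eqn:tri} can be read off from $T_s\cO_Y \simeq \cO_Y$ and $R_s\cO_Y \simeq \cO_Y \oplus \cO_Y\la 2\ra$.

For $x$ in the affine Weyl group, $T_x$ denotes the action of the canonical lift of $x$ to the braid group. We also put
\[
U_s = T_s^{-1}\la 2\ra, \qquad U_w = U_{s_1} \cdots U_{s_k}
\]
for any reduced expression $w = s_1 \cdots s_k$ in $W$.

\subsection{The tilting bundle}

The deep input to this paper is the following theorem of Bezrukavnikov and Mirkovi\'c.

\begin{thm}\label{thm:bm}
There is a $(G \times \Gm)$-equivariant vector bundle $\tilde\cE$ on $Y$ that satisfies~{\rm(T1)} and has the following properties.
\begin{enumerate}
\item For every $x$ in the \textup{(}nonextended\textup{)} affine Weyl group, $T_x$ is right exact for the $\tilde\cE$-$t$-structure.
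\item One can choose a representative $\cE_i$ in each class of indecomposable graded summands of $\tilde\cE$ modulo grading shifts, so that $\bigoplus_i \cE_i$ satisfies~{\rm(T2)}.
\end{enumerate}
\end{thm}

The existence of $\tilde\cE$ and part~(1) are in~\cite[Theorem~1.5.1]{bm}. Part~(2) is the case $e = 0$ of the positivity property $(\star)$, which is formulated in~\cite[\S 5]{bm} and proved in~\cite[\S 6]{bm}. It makes no difference whether~(2) is stated on $Y$ or on the Springer resolution, which is the zero fiber of the smooth map $Y \to \ft$. Indeed, restriction to that fiber replaces $A$ by $A/\ft^*A$, and $\ft^*$ has degree $2$.

\begin{prop}\label{prop:E}
There is a positive tilting bundle $\cE = \bigoplus_{i \in \Lambda} \cE_i$ on $Y$, with $(G \times \Gm)$-equivariant summands $\cE_i$, such that:
\begin{enumerate}
\item For all $s \in S$, the functor $T_s$ is right exact for the $\cE$-$t$-structure.
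\item For all $w \in W$, the object $U_w\cE$ is a vector bundle.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\cE = \bigoplus_i \cE_i$ as in Theorem~\ref{thm:bm}. It defines the same $t$-structure as $\tilde\cE$, so~(1) holds. The finite-dimensional algebra $\End(\tilde\cE)_0$ has a $G$-stable maximal semisimple subalgebra~\cite{mos}. Since $G$ is connected and simply connected, it acts on each simple factor $\End(V_m)$ of this subalgebra through a representation on $V_m$. Hence $\tilde\cE \simeq \bigoplus_m V_m \otimes \cF_m$, where each $\cF_m$ is $(G \times \Gm)$-equivariant and is indecomposable as a graded bundle. Each $\cE_i$ is a shift of some $\cF_m$, and so is equivariant.

For~(2), we may forget the grading. Let $\lambda$ be a regular dominant element of the root lattice, and let $t_\lambda$ be the corresponding translation. Then $\theta_\lambda = T_{t_\lambda}$ and $\ell(t_\lambda) = \ell(t_\lambda w^{-1}) + \ell(w)$; see~\cite[\S 1.1]{ri1}. So $\theta_\lambda T_w^{-1} = T_{t_\lambda w^{-1}}$ is right exact, and its inverse $T_w\theta_{-\lambda}$ is left exact. For a closed point $y \in Y$, the sheaf $\cO_y$ lies in the heart, because $\cE$ is a vector bundle. As $T_w$ is right exact and $T_w\cO_y \simeq T_w\theta_{-\lambda}\cO_y$, the object $T_w\cO_y$ also lies in the heart. Thus
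\[
\Ext^k(T_w^{-1}\cE, \cO_y) \simeq \Ext^k(\cE, T_w\cO_y) = 0
\]
for all $k \ne 0$ and all $y$. This means that $T_w^{-1}\cE$, which is $U_{w^{-1}}\cE$ up to a grading shift, is a vector bundle.
\end{proof}

\begin{rmk}
Some sources let the affine braid group act on the right. Proposition~\ref{prop:E} does not depend on this choice. With the other convention, it is $T_w^{-1}\theta_\lambda$ that is right exact, and the same argument shows that all the $T_w\cE$ are vector bundles. In that case, replace $\cE$ by $\cE^\vee$. The kernel of $T_s$ is symmetric, so Grothendieck duality gives $(T_s\cF)^\vee \simeq T_s^{-1}(\cF^\vee)$ on the ungraded category, and~(2) holds for $\cE^\vee$. Condition~(1) is equivalent to $\Ext^{>0}(\cE, T_s\cE) = 0$, and is unchanged by the replacement.
\end{rmk}

We fix such a bundle $\cE$ from now on, along with its simple objects $\cS_i$.

\begin{lem}\label{lem:descent}
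If $\pi_{s*}\cS_i \ne 0$, then $\cE_i$ is trivial on every fiber of $p_s: \cB \to G/P_s$.
\end{lem}
\begin{proof}
Since $T_s$ is right exact, $T_s^{-1}$ is left exact, and the triangles~\eqref{eqn:tri} show that $R_s$ is exact. From $\pi_s^! \simeq \pi_s^*\la -2\ra$, we obtain
\[
\RHom(R_s\cE, \cS_j) \simeq \RHom(\cE, R_s\cS_j)\la -2\ra.
\]
For every $j$, the right-hand side lies in cohomological degree $0$. Hence a minimal complex for $R_s\cE$ has only one term, in degree $0$. For $j = i$, the right-hand side is nonzero, so some $\cE_i\la n\ra$ is a direct summand of that term. Now $R_s\cE$ is a vector bundle pulled back along $\pi_s$, and $\pi_s$ contracts each fiber of $p_s$ to a point. So $R_s\cE$ is trivial on these fibers, and the same is true of its summands.
\end{proof}

\subsection{Parabolic subgroups}
\label{subsect:par}

Fix $I \subset S$. Let $P \supset B$ be the corresponding parabolic subgroup, and let $w_I$ be the longest element of the subgroup of $W$ generated by $I$. Put
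\[
X = G/P, \qquad d = \dim X = N - \ell(w_I),
\]
and let $p: \cB \to X$ and $f = p \circ \pi: Y \to X$ be the projections. For $s \in S$, put $s' = w_0sw_0$. The subset $I' = \{s' \mid s \in I\}$ defines in the same way a flag variety $X'$, again of dimension $d$, and a map $f': Y \to X'$.

By Proposition~\ref{prop:E}(2), $\cE' = U_{w_0}\cE$ is a second positive tilting bundle. Its summands are the $\cE'_i = U_{w_0}\cE_i$, and its simple objects are the $\cS'_i = U_{w_0}\cS_i$. Define
\[
J = \{ i \in \Lambda \mid \text{$\pi_{s*}\cS_i \ne 0$ for all $s \in I$} \}.
\]

\begin{prop}\label{prop:J}
\begin{enumerate}
\item If $i \notin J$, then $f_*\cS_i = 0$ and $f'_*\cS'_i = 0$.
\item If $i \in J$, then each $\cE_i^{(t)}$ is the pull-back of a vector bundle on $X$.
\end{enumerate}
\end{prop}
\begin{proof}
(1)~Choose $s \in I$ with $\pi_{s*}\cS_i = 0$. Since $f$ factors through $\pi_s$, we have $f_*\cS_i = 0$. The second triangle in~\eqref{eqn:tri} gives $U_s\cS_i \simeq \cS_i[-1]$. The braid relations imply that $U_{s'}U_{w_0} \simeq U_{w_0}U_s$, so
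\[
U_{s'}\cS'_i \simeq \cS'_i[-1] \qquad\text{and}\qquad T_{s'}\cS'_i \simeq \cS'_i[1]\la 2\ra.
\]
Consider $\RHom(\cE', R_{s'}\cS'_i)$. By the second triangle in~\eqref{eqn:tri}, it is concentrated in step $0$. By the first, it is concentrated in step $2$. It therefore vanishes, and so $\pi_{s'*}\cS'_i = 0$. Since $f'$ factors through $\pi_{s'}$, we have $f'_*\cS'_i = 0$.

(2)~Let $\cF = \cE_i^{(t)}$. By Lemma~\ref{lem:descent}, $\cF$ is trivial on the fibers of $p_s$ for all $s \in I$. Choose a reduced expression $w_I = s_1 \cdots s_m$, and let $\phi_k: Q_k \to P/B$ be the Bott--Samelson map for $s_1 \cdots s_k$. The projection $Q_k \to Q_{k-1}$ is a $\PP^1$-bundle, and $\phi_k$ maps its fibers isomorphically onto fibers of $p_{s_k}$. It has a section along which $\phi_k$ restricts to $\phi_{k-1}$. Thus $\phi_k^*\cF$ is the pull-back of $\phi_{k-1}^*\cF$, and by induction it is trivial. Since $\phi_m$ is a birational map of smooth projective varieties, $\cF|_{P/B} \simeq \phi_{m*}\phi_m^*\cF$ is trivial. By equivariance, $\cF$ is trivial on every fiber of $p$. Hence $p_*\cF$ is a vector bundle, and $p^*p_*\cF \simeq \cF$.
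\end{proof}

\section{The Width of the Tilting Bundle}
\label{sect:width}

Propositions~\ref{prop:stag} and~\ref{prop:J} show that $\cE_J$ and $\cE'_J$ both have width at least $d$. In this section, we bound the sum of the two widths from above by a computation in $K$-theory.

Let $K$ be the Grothendieck group of $\Dg(Y)$. It is a $\Z[v,v^{-1}]$-module, with $v$ acting by $\la 1\ra$. We put $q = v^2$, and we write $g \mapsto \bar g$ for the involution $v \mapsto v^{-1}$. Pull-back along $\pi$ identifies $K$ with $K(\cB)[v,v^{-1}]$; the inverse is restriction to the zero section. Let $r: K \to \Z[v,v^{-1}]$ be the graded rank, so that
\[
r(\cF) = \sum_t (\operatorname{rank}\cF^{(t)})\, v^t
\]
for a graded vector bundle $\cF$. For $w \in W$, put $r_w = r \circ U_w$.

By~\eqref{eqn:tri}, we have $U_s = R_s - 1$ and $T_s = R_s - q$ on $K$. Since $U_sT_s = q$, it follows that
\begin{equation}\label{eqn:quad}
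U_s^2 = (q-1)U_s + q.
\end{equation}
The factorization~\eqref{eqn:divisor} gives the explicit formula
\begin{equation}\label{eqn:DL}
U_s(\xi) = p_s^*p_{s*}\bigl((1 - q[\Omega_s])\,\xi\bigr) - \xi.
\end{equation}
As $p_{s*}[\Omega_s] = -1$, the projection formula shows that
\begin{equation}\label{eqn:eigen}
U_s(\xi) = q\,\xi \qquad \text{if $\xi$ is pulled back from $G/P_s$.}
\end{equation}
Let $\epsilon \in K$ be the class of a fiber of $\pi$, which corresponds to the class of a point of $\cB$.

\begin{lem}\label{lem:basis}
The elements $U_w\epsilon$, for $w \in W$, form a basis of $K$ over $\mathbb{Q}(v)$. We have $r_w(\epsilon) = 0$ for $w \ne w_0$, and $r_{w_0}(\epsilon) = (1-q)^N$.
\end{lem}
\begin{proof}
The classes $o_u$ of the structure sheaves of the Schubert varieties $\overline{BuB/B}$ form a basis of $K(\cB)$. Let $K_k \subset K$ be the span of those with $\ell(u) \le k$. Multiplication by a line bundle preserves $K_k$ and is the identity on $K_k/K_{k-1}$. The operator $p_s^*p_{s*}$ sends $o_u$ to $o_{us}$ if $us > u$, and fixes it otherwise (see~\cite{bri}). By~\eqref{eqn:DL}, we have $U_sK_k \subset K_{k+1}$, and $U_so_u \equiv (1-q)o_{us}$ modulo $K_{\ell(u)}$ when $us > u$. By induction,
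\[
U_w\epsilon \equiv (1-q)^{\ell(w)} o_{w^{-1}} \pmod{K_{\ell(w)-1}}.
\]
The lemma follows, because $r$ vanishes on $K_{N-1}$ and $r(o_{w_0}) = 1$.
\end{proof}

For $\cF,\cG \in \Dg(Y)$, the spaces $\Ext^k(\cF,\cG)$ are finitely generated graded $\cO(\fg)$-modules. We may therefore define a sesquilinear form on $K$, with values in $\Z[v,v^{-1}]$, by
\[
(\cF,\cG) = (1-q)^{\dim\fg} \sum_{k,n} (-1)^k \dim\Ext^k(\cF,\cG)_n\, v^n.
\]

\begin{prop}\label{prop:pair}
For all $\xi,\eta \in K$, we have
\begin{equation}\label{eqn:pair}
(\xi,\eta) = \sum_{w \in W} q^{\ell(w_0w)}\, \overline{r_{w_0w}(\xi)}\; r_w(\eta).
\end{equation}
\end{prop}
\begin{proof}
We first check that both sides are unchanged when $U_s$ is applied to $\xi$ and $\eta$. For the left-hand side, this holds because $U_s$ is an autoequivalence commuting with $\la 1\ra$. On the right-hand side, group the terms in pairs $w < ws$, and put $u = w_0ws$, so that $u < us = w_0w$. After dividing by $q^{\ell(u)}$, such a pair contributes
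\begin{equation}\label{eqn:two}
q\,\overline{r_{us}(\xi)}\, r_w(\eta) + \overline{r_u(\xi)}\, r_{ws}(\eta).
\end{equation}
By~\eqref{eqn:quad}, we have $r_wU_s = r_{ws}$ and $r_{ws}U_s = (q-1)r_{ws} + qr_w$, and similarly for $u$. Applying $U_s$ thus turns~\eqref{eqn:two} into
\[
\Bigl((1-q)\,\overline{r_{us}(\xi)} + \overline{r_u(\xi)}\Bigr) r_{ws}(\eta)
+ \overline{r_{us}(\xi)}\Bigl((q-1)\,r_{ws}(\eta) + q\,r_w(\eta)\Bigr),
\]
which is equal to~\eqref{eqn:two}.

By this invariance and Lemma~\ref{lem:basis}, it suffices to prove~\eqref{eqn:pair} for $\eta = \epsilon$ and arbitrary $\xi$. A fiber of $\pi$ is an affine space whose coordinate ring has Hilbert series $(1-q)^{-\dim\fb}$, so $(\xi,\epsilon) = (1-q)^N\, \overline{r(\xi)}$. By Lemma~\ref{lem:basis} again, the right-hand side has the same value.
\end{proof}

\begin{thm}\label{thm:width}
The bundle $\cE_J$ has width $d$. Consequently, the objects $f_*\cS_i$ are staggered bundles on $X$, all of the same degree.
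\end{thm}
\begin{proof}
Let $a$ and $b$ be the smallest and largest steps of $\cE_J$, and let $a'$ and $b'$ be those of $\cE'_J$. Apply~\eqref{eqn:pair} with $\xi = \eta = [\cE_J]$. By~(T1) and~(T2), the left-hand side contains no negative powers of $v$. By Proposition~\ref{prop:E}(2), every term on the right-hand side has nonnegative coefficients. No cancellation can occur, so no individual term contains a negative power of $v$.

The term with $w = 1$ is $q^N\, \overline{r(\cE'_J)}\, r(\cE_J)$. Its lowest exponent gives
\begin{equation}\label{eqn:ineq1}
2N - b' + a \ge 0.
\end{equation}
Next, by Proposition~\ref{prop:J}(2) and~\eqref{eqn:eigen}, we have $U_{w_I}\xi = q^{\ell(w_I)}\xi$. Since $U_{w_0} = U_{w_0w_I}U_{w_I}$, it follows that
\[
r_{w_I}(\xi) = q^{\ell(w_I)}\, r(\cE_J) \qquad\text{and}\qquad
r_{w_0w_I}(\xi) = q^{-\ell(w_I)}\, r(\cE'_J).
\]
The term with $w = w_0w_I$ is therefore $q^{-\ell(w_I)}\, \overline{r(\cE_J)}\, r(\cE'_J)$, and its lowest exponent gives
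\begin{equation}\label{eqn:ineq2}
-2\ell(w_I) - b + a' \ge 0.
\end{equation}
Adding~\eqref{eqn:ineq1} and~\eqref{eqn:ineq2}, we obtain
\[
(b - a) + (b' - a') \le 2N - 2\ell(w_I) = 2d.
\]
By Proposition~\ref{prop:J}(1), we may apply Proposition~\ref{prop:stag} both to $(\cE, f, J)$ and to $(\cE', f', J)$. This gives $b - a \ge d$ and $b' - a' \ge d$. Hence $b - a = d$, and the last assertion is Proposition~\ref{prop:stag}(3).
\end{proof}

\section{Beilinson Resolutions on Flag Varieties}
\label{sect:main}

\begin{thm}\label{thm:main}
Let $G$ be a simply connected complex semisimple group, let $P$ be a parabolic subgroup, and let $X = G/P$ and $d = \dim X$. There is an exact sequence of $G$-equivariant sheaves on $X \times X$
\[
0 \to \cC_d \to \cdots \to \cC_1 \to \cC_0 \to \cO_\Delta \to 0,
\qquad
\cC_j = \bigoplus_{i \in J} \cV_{i,a+j} \boxtimes \cM_{i,a+j}^\vee,
\]
in which $J$ is a finite set and the $\cV_{i,t}$ and $\cM_{i,t}$ are homogeneous vector bundles on $X$.
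\end{thm}
\begin{proof}
We may assume that $P \supset B$, and use the notation of Section~\ref{subsect:par}. The map $p: \cB \to X$ is smooth and satisfies $p_*\cO_\cB \simeq \cO_X$. The other hypotheses of Theorem~\ref{thm:crit} hold by Propositions~\ref{prop:E} and~\ref{prop:J} and Theorem~\ref{thm:width}.
\end{proof}

Since the resolution is equivariant, it also induces a resolution of the relative diagonal of the $G/P$-bundle associated to any principal $G$-bundle. Its first consequence on $X$ itself is an analogue of Beilinson's spectral sequence and of Hilbert's syzygy theorem.

\begin{cor}\label{cor:syz}
For every coherent sheaf $\cF$ on $X$, there is a spectral sequence
\[
E_1^{-j,k} = \bigoplus_{i \in J} \cV_{i,a+j} \otimes H^k(X, \cM_{i,a+j}^\vee \otimes \cF),
\qquad 0 \le j,k \le d,
\]
converging to $\cF$ in total degree $0$. If $\mathcal{L}$ is ample and $m \gg 0$, then $\cF \otimes \mathcal{L}^m$ has a resolution of length at most $d$ whose $j$-th term is a direct sum of copies of the bundles $\cV_{i,a+j}$.
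\end{cor}
\begin{proof}
Tensor the resolution with $\mathrm{pr}_2^*\cF$ in the derived category, and apply $\mathrm{pr}_{1*}$. For $\cF \otimes \mathcal{L}^m$ with $m \gg 0$, Serre vanishing leaves only the row $k = 0$.
\end{proof}

\begin{cor}\label{cor:fields}
For a fixed root system, the flag varieties over an algebraically closed field have Beilinson resolutions whenever the characteristic is $0$ or sufficiently large.
\end{cor}
\begin{proof}
The resolution of Theorem~\ref{thm:main} is defined, and exact, over some finitely generated subring $R \subset \C$. Its terms and $\cO_\Delta$ are flat over $R$, so it stays exact after any base change. The ring $R$ admits homomorphisms to $\overline{\mathbb{Q}}$ and to $\overline{\mathbb{F}}_l$ for all but finitely many primes $l$.
\end{proof}

The \emph{diagonal dimension} of a smooth projective variety~\cite{bf,el} is the least $n$ such that $\cO_\Delta$ can be built from a single external product $\cF \boxtimes \cG$ using sums, shifts, summands, and at most $n$ cones. It lies between the Rouquier dimension and twice the Krull dimension, and the Rouquier dimension is at least the Krull dimension~\cite[\S 7]{rou}.

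\begin{cor}\label{cor:ddim}
Let $X$ be a variety over a field $k$ of characteristic $0$ that becomes a flag variety over $\bar k$. Then the diagonal dimension of $X$ is $\dim X$.
\end{cor}
\begin{proof}
By Corollary~\ref{cor:fields}, $X_L$ has a Beilinson resolution for some finite extension $L$ of $k$. Push it forward to $X \times_k X$. The result is a resolution of $\cO_\Delta^{\oplus[L:k]}$ of length $\dim X$. Since $\Spec L$ is open and closed in $\Spec(L \otimes_k L)$, the direct image of $\cV \boxtimes_L \cV'$ is a summand of the external product of the direct images of $\cV$ and $\cV'$. This gives the upper bound, and the lower bound was recalled above.
\end{proof}

In particular, the Rouquier dimension of $X$ is $\dim X$, as Orlov's conjecture~\cite{orl} predicts. That conjecture would not by itself give Corollary~\ref{cor:ddim}, still less Theorem~\ref{thm:main}: curves of positive genus have Rouquier dimension $1$~\cite{orl} but diagonal dimension $2$~\cite{ola}.

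\section{Examples}
\label{sect:examples}

\subsection{Projective space}

Theorem~\ref{thm:crit} contains Beilinson's original resolution. Take $Y = Z = X = \PP^n$, and let $\cE_i = \cO(i)\la i\ra$ for $0 \le i \le n$. Then $\cE$ is a positive tilting bundle of width $n$. Its simple objects are $\cS_i = \Omega^i(i)[i]\la i\ra$, which have staggered degree $0$. The resulting terms are $\cC_j = \Omega^j(j) \boxtimes \cO(-j)$.

The hypothesis on the width cannot be dropped from Proposition~\ref{prop:stag}(3). On $\PP^1$, the bundle $\cO \oplus \cO(1)\la 2\ra$ is a positive tilting bundle of width $2$. Its simple objects $\cO$ and $\cO(-1)[1]\la 2\ra$ have staggered degrees $0$ and $1$, the two endpoints of the interval $[a,b-d]$.

\subsection{The Grothendieck resolution for $SL_2$}

Here $Y$ is the total space of $\cO(-1)^{\oplus 2}$ over $\PP^1$, and we may take $\cE = \cO \oplus \cO(1)\la 1\ra$. The second tilting bundle is $\cE' = \cO\la 2\ra \oplus \cO(-1)\la 1\ra$. Thus $r(\cE) = 1 + v$ and $r(\cE') = v + v^2$, and Proposition~\ref{prop:pair} reads
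\[
(\cE,\cE) = v^2(v^{-1} + v^{-2})(1+v) + (1 + v^{-1})(v + v^2) = 2 + 4v + 2v^2.
\]
Both~\eqref{eqn:ineq1} and~\eqref{eqn:ineq2} are equalities. The simple objects are $\cO_{\PP^1}$ and $\cO_{\PP^1}(-1)[1]\la 1\ra$, supported on the zero section. They have different cohomological degrees but the same staggered degree, and they yield the resolution
\[
0 \to \cO(-1) \boxtimes \cO(-1) \to \cO \boxtimes \cO \to \cO_\Delta \to 0.
\]

\end{document}
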